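\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{ex}[teo]{Example}
\newtheorem{qu}[teo]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\Ah}{\hat{A}}

\begin{document}

\title{Real uniruled spin varieties and the $\hat A$-genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a real smooth projective uniruled variety whose complex locus has a spin structure invariant under conjugation. We prove that, if $X(\R)$ is connected, then its $\Ah$-genus is zero.

Unlike the theorems of Comessatti, Koll\'ar and Viterbo, this restricts simply connected real loci. In dimension $4$ they have signature zero, so that the K3 surface is excluded. In dimension $4k\geq 8$ they carry a metric of positive scalar curvature.

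The result is optimal for Pontryagin numbers: the real loci of rational spin varieties satisfy no other linear relation.

The method is to follow a square root of the canonical class along the minimal model program, and to apply the fixed point formula for the Dirac operator to complex conjugation.
\end{abstract}

\maketitle

\tableofcontents

\section*{INTRODUCTION}

Which closed connected manifolds are the real locus of a smooth projective rational variety? Nash \cite{nash} suggested that all of them might be. This is false, and the known obstructions apply, more generally, to uniruled varieties.

In dimension $2$, Comessatti's theorem \cite{Co14} excludes the orientable surfaces of genus at least two. In dimension $3$, Koll\'ar \cite{Ko98} showed by the minimal model program that very few orientable manifolds occur. His list was sharpened by Catanese and Mangolte \cite{CM} for rationally connected 3-folds fibred by rational curves, and by Mangolte and Welschinger \cite{MW} for Sol manifolds; see \cite{Ki} for recent work on Fano 3-folds. In every dimension at least $3$, a theorem of Viterbo and Eliashberg \cite{Kh} excludes the hyperbolic manifolds. The question is also the remaining obstacle to approximating submanifolds of $\R^n$ of codimension at least two by rational ones, as Banecki has recently shown \cite{Ba}.

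Every manifold excluded by these theorems has a nontrivial fundamental group. As far as we know, no restriction of this kind has been found on simply connected real loci. The first dimension where one could exist is $4$. There the main tool of \cite{Ko98} and \cite{CM}, the classification of terminal singularities, is no longer available.

In this note we find such a restriction, in every dimension divisible by $4$, for the varieties whose canonical class is divisible by two. The minimal model program is again the main tool, but we need no description of its steps or of its singularities.

Let us state the results precisely. A real variety $X$ is assumed to be geometrically irreducible, and $\sigma$ denotes the complex conjugation on $X(\C)$. When $\dim X$ is even, $\sigma$ preserves the orientation, and so it acts on the set of spin structures.

\begin{df}\label{def:spin}
A real smooth projective variety $X$ of even dimension is \emph{spin} if $X(\C)$ has a spin structure whose isomorphism class is fixed by $\sigma$.
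\end{df}

If $X$ is rationally connected, then $X(\C)$ is simply connected and has at most one spin structure. In this case the definition only asks that $K_X$ be divisible by two over $\C$.

\begin{teo}\label{teo:main}
Let $X$ be a real smooth projective uniruled spin variety of dimension $4k$. Then the connected components $N_1,\dots,N_r$ of $X(\R)$ can be oriented in such a way that
$$\Ah(N_1)+\dots+\Ah(N_r)=0 .$$
In particular, if $X(\R)$ is connected, then $\Ah(X(\R))=0$.
\end{teo}

Recall that the real locus of a smooth projective variety which is rational over $\R$ is connected. Recall also that the $\Ah$-genus is multiplicative and equals $2$ on the K3 surface. Thus no product of K3 surfaces is the real locus of a uniruled spin variety.

We shall deduce Theorem \ref{teo:main} from the following statement about complex varieties.

\begin{teo}\label{teo:vanishing}
Let $X$ be a complex smooth projective uniruled variety, and let $\theta$ be a line bundle with $\theta^{\otimes2}\cong K_X$. Then $H^q(X,\theta)=0$ for every $q$.
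\end{teo}

For Fano varieties this is Kodaira vanishing. When $X$ has a K\"ahler metric of positive scalar curvature, it follows from the Lichnerowicz formula, as in Hitchin's paper \cite{Hi}. However, Sha and Wang \cite{SW} have shown that a uniruled variety may have no such metric. The passage from Theorem \ref{teo:vanishing} to Theorem \ref{teo:main} uses classical tools: Hitchin's description of harmonic spinors, and the fixed point formula of Atiyah, Bott and Singer in the form applied to involutions by Atiyah and Hirzebruch \cite{AH}.

Comessatti's theorem says that an orientable real locus of a rational surface has a metric of nonnegative curvature. For simply connected real loci, Theorem \ref{teo:main} has a similar geometric meaning.

\begin{cor}\label{cor:simply}
Let $X$ be a real smooth projective uniruled spin variety of dimension $4k$. Suppose that $X(\R)$ is nonempty, connected and simply connected.
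\begin{enumerate}
\item If $k=1$, then $X(\R)$ is homeomorphic to $S^4$ or to a connected sum of $S^2$-bundles over $S^2$.
\item If $k\geq2$, then $X(\R)$ has a Riemannian metric of positive scalar curvature.
\end{enumerate}
\end{cor}

A real variety is \emph{maximal} if $X(\R)$ and $X(\C)$ have the same total Betti number modulo $2$. For these varieties the spin hypothesis can be replaced by orientability of the real locus, which is the hypothesis of \cite{Ko98} and \cite{CM}.

\begin{cor}\label{cor:maximal}
Let $X$ be a maximal real smooth projective uniruled variety of dimension $4k$. If $X(\R)$ is connected and orientable, then $\Ah(X(\R))=0$.
\end{cor}

One may ask whether other Pontryagin numbers vanish, at least when $X$ is rational. They do not. Hence the span of the real loci of rational spin varieties in rational oriented bordism is completely determined.

\begin{teo}\label{teo:sharp}
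Let $k\geq1$. The following subspaces of $\Omega^{SO}_{4k}\otimes\Q$ coincide:
\begin{enumerate}
\item the kernel of the $\Ah$-genus;
\item the span of the connected real loci of smooth projective uniruled spin varieties;
\item the span of the simply connected real loci of smooth projective spin varieties which are rational over $\R$.
\end{enumerate}
\end{teo}

The same subspace is spanned by the spin manifolds with a nontrivial circle action \cite{AH}, and by those of positive scalar curvature \cite{GL}.

We should say plainly what is not proved. Our spin hypothesis concerns $X(\C)$. It is not a birational invariant, and it fails, for example, for a conic bundle with a reducible fibre. So Theorem \ref{teo:main} is not a counterexample to Nash's conjecture for simply connected manifolds. It shows that a rational model of the K3 surface, if one exists, has a canonical class which is not divisible by two. Whether such a model exists is left open, see Question \ref{question}.

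The note is organized as follows. Section \ref{sec:index} reduces Theorem \ref{teo:main} to Theorem \ref{teo:vanishing}, which is proved in Section \ref{sec:mmp}. The two corollaries are deduced in Section \ref{sec:cor}. Section \ref{sec:rational} constructs the rational varieties needed for Theorem \ref{teo:sharp}. Finally, Section \ref{sec:examples} shows by examples that no hypothesis of Theorem \ref{teo:main} can simply be dropped.

\section{Complex conjugation and harmonic spinors}\label{sec:index}

We recall two classical results. Let $M$ be a closed connected Riemannian spin manifold of even dimension, and let $\mathcal H=\mathcal H^+\oplus\mathcal H^-$ be the kernel of its Dirac operator.

\begin{teo}[{\cite[\S2]{Hi}}]\label{teo:hitchin}
Suppose that $M$ is K\"ahler. Then its spin structures correspond to the holomorphic line bundles $\theta$ with $\theta^{\otimes2}\cong K_M$, and
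$$\mathcal H\cong\bigoplus_q H^q(M,\theta).$$
\end{teo}

Now let $\sigma\neq\mathrm{id}$ be an isometric involution of $M$ which preserves the orientation and the isomorphism class of the spin structure. Choose a lift $\hat\sigma$ of $\sigma$ to the spin structure. It acts on $\mathcal H^+$ and on $\mathcal H^-$.

Every component $N$ of the fixed set of $\sigma$ is orientable \cite{Ed}; for complex conjugation see also \cite[2.9.1]{DK}. Choose an orientation of $N$ and let $2s$ be its codimension. Write the Pontryagin class of its normal bundle formally as $\prod_{j=1}^s(1+y_j^2)$, and write $\hat{\mathcal A}(TN)$ for the total $\Ah$-class.

\begin{teo}[{\cite[\S5]{AS}, \cite{AH}, \cite[Chapter 6]{BGV}}]\label{teo:gspin}
There are signs $e_N=\pm1$ such that
$$\operatorname{tr}(\hat\sigma|\mathcal H^+)-\operatorname{tr}(\hat\sigma|\mathcal H^-)
=\sum_N e_N\, i^{s}\int_N\hat{\mathcal A}(TN)\prod_{j=1}^{s}\frac{1}{2\cosh(y_j/2)} .$$
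\end{teo}

For a complex conjugation the right-hand side simplifies.

\begin{prop}\label{prop:index}
Let $X$ be a real smooth projective spin variety of dimension $4k$, and let $\theta$ correspond to an invariant spin structure. Then the components $N_1,\dots,N_r$ of $X(\R)$ can be oriented in such a way that
$$\Big|\sum_{l=1}^r\Ah(N_l)\Big|\leq\sum_q\dim H^q(X_\C,\theta).$$
\end{prop}

\begin{proof}
Embed $X$ in a projective space over $\R$, and give $X(\C)$ the Fubini--Study metric. This metric is K\"ahler, and $\sigma$ is an isometry with fixed set $X(\R)$.

Let $N$ be a component of $X(\R)$. Multiplication by $i$ identifies its normal bundle with $TN$. Hence $s=2k$, and the $y_j$ can be taken to be the Pontryagin roots $x_1,\dots,x_{2k}$ of $TN$. The integrand in Theorem \ref{teo:gspin} is then
$$\prod_{j=1}^{2k}\frac{x_j/2}{\sinh(x_j/2)}\cdot\frac1{2\cosh(x_j/2)}
=2^{-2k}\prod_{j=1}^{2k}\frac{x_j}{\sinh x_j}.$$
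The last product is obtained from $\hat{\mathcal A}(TN)$ by replacing each $x_j$ with $2x_j$. Only its part of degree $2k$ in the $x_j$ contributes to the integral, and the substitution multiplies this part by $2^{2k}$. So the integral is exactly $\Ah(N)$.

The factor $e_Ni^{s}$ equals $\pm1$, and we absorb it into the orientation of $N$. We obtain
$$\sum_l\Ah(N_l)=\operatorname{tr}(\hat\sigma|\mathcal H^+)-\operatorname{tr}(\hat\sigma|\mathcal H^-).$$
Since $\hat\sigma$ is unitary, the right-hand side has absolute value at most $\dim\mathcal H$. We conclude by Theorem \ref{teo:hitchin}.
\end{proof}

Thus Theorem \ref{teo:main} follows from Theorem \ref{teo:vanishing}, applied to $X_\C$.

\section{Half-canonical divisors and the minimal model program}\label{sec:mmp}

In this section all varieties are complex and projective. In particular, the minimal model program is not required to respect a real structure. We use the following two theorems.

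\begin{teo}[{\cite[Corollary 1.3.3]{BCHM}}]\label{teo:bchm}
Let $X$ be smooth, with $K_X$ not pseudoeffective. Then there is a finite sequence
$$X=X_0\dashrightarrow X_1\dashrightarrow\dots\dashrightarrow X_m$$
of $K$-negative divisorial contractions and flips, and a morphism $g\colon X_m\to B$ with $\dim B<\dim X$ and $-K_{X_m}$ $g$-ample. All the $X_i$ are $\Q$-factorial and terminal.
\end{teo}

\begin{teo}[Kawamata--Viehweg, {\cite[Theorem 1-2-5 and Remark 1-2-6]{KMM}}]\label{teo:kv}
Let $(Y,\Delta)$ be a klt pair, let $f\colon Y\to Z$ be a projective morphism, and let $D$ be a $\Q$-Cartier Weil divisor with integer coefficients. If $D-(K_Y+\Delta)$ is $f$-ample, then $R^qf_*\hol_Y(D)=0$ for $q>0$.
\end{teo}

\begin{df}
A \emph{half-canonical divisor} on a normal variety $Y$ is a Weil divisor $\Theta$ with integer coefficients such that $2\Theta$ is the divisor of a rational differential form of top degree. We then take $K_Y=2\Theta$.
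\end{df}

Neither a divisorial contraction nor a flip extracts a divisor. So under both, the push-forward of a half-canonical divisor is again half-canonical. It need not be Cartier, but Theorem \ref{teo:kv} allows for this.

In the next three lemmas, $Y$ is $\Q$-factorial and terminal, and $\Theta$ is a half-canonical divisor on $Y$. We shall use the following remark in each of them. If $f\colon Y\to Z$ is a morphism with $-K_Y$ $f$-ample, then $\Theta-K_Y=-\frac12K_Y$ is $f$-ample too, and therefore
\begin{equation}\label{eq:higher}
R^qf_*\hol_Y(\Theta)=0\qquad\text{for }q>0 .
\end{equation}

\subsection{Divisorial contractions}

\begin{lem}\label{lem:div}
Let $f\colon Y\to Z$ be a $K$-negative divisorial contraction, and let $\Theta_Z=f_*\Theta$. Then $H^q(Y,\hol_Y(\Theta))\cong H^q(Z,\hol_Z(\Theta_Z))$ for every $q$.
\end{lem}

\begin{proof}
By \eqref{eq:higher} and the Leray spectral sequence, it is enough to show that $f_*\hol_Y(\Theta)=\hol_Z(\Theta_Z)$.

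Let $E$ be the exceptional divisor. The variety $Z$ is $\Q$-factorial, and $K_Y=f^*K_Z+aE$ with $a>0$. Dividing by two, we get
$$\Theta=f^*\Theta_Z+\tfrac a2E .$$
Let $U\subset Z$ be open and let $h$ be a rational function. Suppose that $\operatorname{div}_Z(h)+\Theta_Z\geq0$ on $U$. Pulling back and adding $\frac a2E$, we find that $\operatorname{div}_Y(h)+\Theta\geq0$ on $f^{-1}(U)$. The converse implication follows by pushing forward.
\end{proof}

\subsection{Flips}
After a flip the canonical class is relatively ample, so \eqref{eq:higher} does not apply. We carry a boundary across the flip instead.

\begin{lem}\label{lem:flip}
Let $f\colon Y\to Z$ be a flipping contraction with flip $f^+\colon Y^+\to Z$, and let $\Theta^+$ be the strict transform of $\Theta$. Then
$$H^q(Y,\hol_Y(\Theta))\cong H^q(Y^+,\hol_{Y^+}(\Theta^+))$$
for every $q$.
\end{lem}

\begin{proof}
Put $\Theta_Z=f_*\Theta$. The morphisms $f$ and $f^+$ are small, so that
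$$f_*\hol_Y(\Theta)=\hol_Z(\Theta_Z)=f^+_*\hol_{Y^+}(\Theta^+).$$
In view of \eqref{eq:higher}, it remains to show that $R^qf^+_*\hol_{Y^+}(\Theta^+)=0$ for $q>0$.

Choose an ample Cartier divisor $A$ on $Z$ such that $f^*A-K_Y$ is ample. Take $b\geq2$ such that $b(f^*A-K_Y)$ is very ample, take a general member $H$ of its linear system, and put $\Delta=\frac1bH$. Then $(Y,\Delta)$ is klt and $K_Y+\Delta\sim_\Q f^*A$.

Let $\Delta_Z$ and $\Delta^+$ be the transforms of $\Delta$ on $Z$ and on $Y^+$. The divisor $K_Z+\Delta_Z\sim_\Q A$ is $\Q$-Cartier. Since $f$ and $f^+$ are small,
$$K_Y+\Delta=f^*(K_Z+\Delta_Z),\qquad K_{Y^+}+\Delta^+=(f^+)^*(K_Z+\Delta_Z).$$
Hence $(Y,\Delta)$ and $(Y^+,\Delta^+)$ have the same discrepancies, and $(Y^+,\Delta^+)$ is klt. Finally,
$$\Theta^+-(K_{Y^+}+\Delta^+)\sim_\Q\tfrac12K_{Y^+}-(f^+)^*A$$
is $f^+$-ample, because $K_{Y^+}$ is. Theorem \ref{teo:kv} gives the required vanishing.
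\end{proof}

\subsection{Mori fibre spaces}

\begin{lem}\label{lem:mfs}
Let $g\colon Y\to B$ be a surjective morphism with $\dim B<\dim Y$ and $-K_Y$ $g$-ample. Then $H^q(Y,\hol_Y(\Theta))=0$ for every $q$.
\end{lem}

\begin{proof}
By \eqref{eq:higher}, it is enough to show that $g_*\hol_Y(\Theta)=0$. A nonzero section over a nonempty open set $U\subset B$ would give an effective divisor $D\sim\Theta$ on $g^{-1}(U)$. Choose a point of $g^{-1}(U)$ outside $D$, and a complete irreducible curve $C$ through it which is contained in a fibre. Then $D\cdot C\geq0$, whereas $\Theta\cdot C=\frac12K_Y\cdot C<0$. This is a contradiction.
\end{proof}

We can now prove the two main statements.

\begin{proof}[Proof of Theorems \ref{teo:vanishing} and \ref{teo:main}]
Write $\theta=\hol_X(\Theta)$. Then $\Theta$ is half-canonical. A uniruled variety is covered by free rational curves, on which $K_X$ has negative degree. So $K_X$ is not pseudoeffective, and Theorem \ref{teo:bchm} applies.

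Let $\Theta_i$ be the push-forward of $\Theta$ to $X_i$. By Lemmas \ref{lem:div} and \ref{lem:flip}, the groups $H^q(X_i,\hol_{X_i}(\Theta_i))$ do not depend on $i$. By Lemma \ref{lem:mfs}, they vanish for $i=m$. This proves Theorem \ref{teo:vanishing}, and Theorem \ref{teo:main} follows from Proposition \ref{prop:index}.
\end{proof}

\section{Simply connected real loci and maximal varieties}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:simply}]
Put $N=X(\R)$. By Theorem \ref{teo:main}, $\Ah(N)=0$.

Suppose that $k=1$. The signature of $N$ is $-8\Ah(N)=0$. So its intersection form is a sum of hyperbolic planes if it is even, and a sum of copies of $\langle1\rangle\oplus\langle-1\rangle$ if it is odd. These are the forms of connected sums of the two $S^2$-bundles over $S^2$. By Freedman's theorem \cite{Fr}, a smooth closed simply connected 4-manifold is determined up to homeomorphism by its form.

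Suppose that $k\geq2$. If $N$ is not spin, it has a metric of positive scalar curvature by the theorem of Gromov and Lawson \cite{GL}. If $N$ is spin, Stolz's theorem \cite{St} gives such a metric as soon as $\alpha(N)=0$. In dimension $4k$, the invariant $\alpha(N)$ equals $\Ah(N)$ or $\frac12\Ah(N)$.
\end{proof}

Corollary \ref{cor:maximal} follows from Theorem \ref{teo:main} and the next lemma, which is a standard application of Smith theory.

\begin{lem}
A maximal real smooth projective variety $X$ of dimension $n=4k$ with orientable real locus is spin.
\end{lem}

\begin{proof}
Let $G=\{1,\sigma\}$, and use coefficients in $\Z/2$. Since $X$ is maximal, the restriction map
$$H^*_G(X(\C))\longrightarrow H^*_G(X(\R))=H^*(X(\R))[u]$$
is injective \cite[Chapter VII, \S1]{Br}.

The tangent bundle of $X(\C)$ defines a real vector bundle $\mathcal T$ on the Borel construction $X(\C)\times_GEG$. Its restriction to $X(\R)\times BG$ is $T\oplus(T\otimes\lambda)$, where $T$ is the tangent bundle of $X(\R)$ and $\lambda$ is the line bundle with $w_1(\lambda)=u$. We have $w_1(T)=0$, and both $n$ and $\binom n2$ are even. Therefore
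\begin{align*}
w_1(T\otimes\lambda)&=w_1(T)+nu=0,\\
w_2(T\otimes\lambda)&=w_2(T)+(n-1)w_1(T)u+\tbinom n2u^2=w_2(T).
\end{align*}
So $w_1(\mathcal T)$ and $w_2(\mathcal T)$ restrict to zero, and by injectivity they vanish. Hence $\mathcal T$ has a spin structure. Its pull-back to the double cover $X(\C)\times EG$ is a spin structure on $X(\C)$ whose class is fixed by $\sigma$.
\end{proof}

\section{Rational spin varieties}\label{sec:rational}

This section is devoted to the proof of Theorem \ref{teo:sharp}. The inclusion (3) $\subset$ (2) is clear, and (2) $\subset$ (1) is Theorem \ref{teo:main}. We have to prove that (1) $\subset$ (3).

Let $Y$ be a complex smooth projective variety of dimension $2k$, and let $R(Y)$ be its Weil restriction to $\R$. Thus $R(Y)$ is a real variety of dimension $4k$, with complex locus $Y\times\overline Y$ and real locus $Y$.

Suppose that $Y$ is rational and spin. Then $R(Y)$ is rational over $\R$, because the Weil restriction of an affine space is an affine space. Its real locus is simply connected. Its complex locus is simply connected and spin, so that $R(Y)$ is spin in the sense of Definition \ref{def:spin}.

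Let $I_k\subset\Omega^{SO}_{4k}\otimes\Q$ be the span of the complex smooth projective rational spin varieties of dimension $2k$. By the above, it is enough to show that $I_k$ contains the kernel of $\Ah$.

We use the universal elliptic genus
$$\varphi\colon\Omega^{SO}_*\otimes\Q\longrightarrow\Q[\delta,\varepsilon],\qquad\deg\delta=4,\quad\deg\varepsilon=8,$$
and the following two of its properties.

\begin{teo}[{\cite{Oc}, \cite[Chapters 4 and 6]{HBJ}}]\label{teo:elliptic}\leavevmode
\begin{enumerate}
\item The kernel of the ring homomorphism $\varphi$ is spanned by the projective bundles $\PP(E)$, where $E$ is a complex vector bundle of even rank on a closed oriented manifold.
\item There is a substitution $\delta=-\frac18-3q+O(q^2)$, $\varepsilon=q+O(q^2)$ under which, for every closed oriented manifold $M$ of dimension $4k$,
$$\varphi(M)=\Ah(M)-\Ah(M,\,TM\otimes\C-4k)\,q+O(q^2).$$
\end{enumerate}
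\end{teo}

In particular, $\Ah(M)=0$ if and only if $\varphi(M)$ is divisible by $\varepsilon$.

\subsection{Projective bundles}

\begin{lem}\label{lem:kernel}
The space $I_k$ contains the kernel of $\varphi$ in degree $4k$.
\end{lem}

\begin{proof}
Fix an even rank $r$. The class of $\PP(E)$ depends linearly on the class of the pair (base, $E$) in
$$\Omega_*^{SO}(BU(r))\otimes\Q\cong\Omega_*^{SO}\otimes H_*(BU(r);\Q).$$
This group is spanned by the pairs in which the base $Z$ is a product of complex projective spaces and $E=L_1\oplus\dots\oplus L_r$ is a sum of line bundles. For such a pair, $\PP(E)$ is a smooth projective rational variety. As $r$ is even, it is spin whenever
\begin{equation}\label{eq:parity}
c_1(Z)+c_1(L_1)+\dots+c_1(L_r)\equiv0\pmod 2 .
\end{equation}

Fix $Z$. The Pontryagin numbers of $\PP(E)$ are polynomial functions of
$$(c_1(L_1),\dots,c_1(L_r))\in H^2(Z,\Z)^r .$$
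The solutions of \eqref{eq:parity} form a coset of a sublattice of finite index, so they are Zariski dense. Hence a linear combination of Pontryagin numbers which vanishes on $I_k$ vanishes on all these $\PP(E)$. We conclude by Theorem \ref{teo:elliptic}(1).
\end{proof}

\subsection{Quadric surface bundles}
Projective bundles are not enough, since their elliptic genus is zero. The missing classes come from fibrations with singular fibres.

\begin{lem}\label{lem:quadric}
For every $k\geq2$ there is a complex smooth projective rational spin variety $Y_k$ of dimension $2k$ such that
$$\varphi(Y_k)\equiv c_k\,\delta^{k-2}\varepsilon\pmod{\varepsilon^2},\qquad c_k\neq0 .$$
\end{lem}

\begin{proof}
Let $B=(\PP^1)^{2k-2}$ and $L=\hol_B(1,\dots,1)$, so that $K_B=-2L$. Put
$$\mathcal E=\hol_B^{\oplus2}\oplus\hol_B(-L)^{\oplus2}.$$
Let $\pi\colon P\to B$ be the associated $\PP^3$-bundle, with tautological class $\xi$ normalized by $\pi_*\hol_P(\xi)=\mathcal E$. It has fibre coordinates $z,w\in H^0(P,\xi)$ and $x,y\in H^0(P,\xi+L)$.

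Choose general sections $f,g\in H^0(B,2L)$, and let $Y=Y_k\in|2\xi+2L|$ be the hypersurface
$$xy=fz^2+gw^2 .$$
At a singular point of $Y$ we would have
$$x=y=fz=gw=0,\qquad z^2\,df+w^2\,dg=0,\qquad (z,w)\neq(0,0).$$
This is impossible, because the divisors of $f$ and $g$ are smooth and transversal. So $Y$ is smooth. It is connected, since the fibres of $Y\to B$ are, and it is rational, since its equation is linear in $y$.

We have $K_P=K_B-2L-4\xi$, whence $K_Y=-2(L+\xi)$ by adjunction. Thus $Y$ is spin, with $\theta=\hol_Y(-L-\xi)$.

The sheaves $\hol_P(-j\xi)$ have no direct images for $j=1,2,3$. The exact sequence of the divisor $Y\subset P$ therefore gives
$$R\pi_*\hol_Y(-\xi)=0,\qquad R\pi_*\hol_Y=\hol_B,\qquad R\pi_*\hol_Y(\xi)=\mathcal E .$$
It follows that $\chi(\theta)=\chi(\theta\otimes\pi^*T_B)=0$, and that
\begin{align*}
\chi(\theta(\xi))&=\chi(B,-L)=0,\\
\chi(\theta(\xi+L))&=\chi(\hol_B)=1,\\
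\chi(\theta(2\xi+2L))&=\chi(B,\mathcal E(L))=2\cdot2^{2k-2}+2 .
\end{align*}
In the Grothendieck group of $Y$, the Euler sequence and the normal sequence give
$$T_Y=\pi^*T_B+2\,\hol(\xi)+2\,\hol(\xi+L)-\hol-\hol(2\xi+2L).$$
Hence $\chi(\theta\otimes T_Y)=-2^{2k-1}$. By Serre duality, $\chi(\theta\otimes\Omega^1_Y)$ has the same value.

By the Riemann--Roch theorem, $\Ah(Y,V)=\chi(\theta\otimes V)$ for every holomorphic vector bundle $V$. Therefore
$$\Ah(Y)=0,\qquad\Ah(Y,TY\otimes\C)=-2^{2k}.$$
By Theorem \ref{teo:elliptic}(2), $\varphi(Y)=2^{2k}q+O(q^2)$. So $\varphi(Y)$ is divisible by $\varepsilon$, and the coefficient of $\delta^{k-2}\varepsilon$ is not zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:sharp}]
If $k=1$, the kernel of $\Ah$ is zero and there is nothing to prove. Let $k\geq2$. For $1\leq b\leq k/2$, the product
$$Y_2^{\,b-1}\times Y_{k-2b+2}$$
is a rational spin variety of dimension $2k$. By Lemma \ref{lem:quadric}, its elliptic genus is congruent modulo $\varepsilon^{b+1}$ to a nonzero multiple of $\delta^{k-2b}\varepsilon^b$. These genera thus form a basis of the part of degree $4k$ of the ideal $(\varepsilon)$.

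Together with Lemma \ref{lem:kernel}, this shows that $I_k$ contains every class of degree $4k$ whose elliptic genus is divisible by $\varepsilon$. These classes form the kernel of $\Ah$.
\end{proof}

\section{Three examples and a question}\label{sec:examples}

All three examples are 4-folds. The first shows that uniruledness is needed in Theorem \ref{teo:main}.

\begin{ex}\rm
Let $S$ be a complex projective K3 surface. Then $R(S)$ has trivial canonical class and simply connected complex locus, so it is spin. Its real locus is $S$, and $\Ah(S)=2$.
\end{ex}

The second shows that the spin hypothesis cannot be replaced by orientability of the real locus, even for rational varieties.

\begin{ex}\label{ex:cp2}\rm
The variety $R(\PP^2)$ is rational over $\R$. Its real locus is $\PP^2(\C)$, which has $\Ah=-\frac18$.
\end{ex}

The third shows that the sum in Theorem \ref{teo:main} need not vanish term by term.

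\begin{ex}\rm
On $R(\PP^2)$, let $H$ be the class of bidegree $(1,1)$. The standard Hermitian form is a real section $h$ of $H$ with no real zeros. Let $s$ be a general small real perturbation of $h^2$, and let $X$ be the double cover $w^2=s$. Then $X$ is smooth, and $K_X=-3H+H=-2H$. So $X$ is a spin Fano 4-fold. Its real locus consists of two copies of $\PP^2(\C)$, each with nonzero $\Ah$-genus.
\end{ex}

The real locus in Example \ref{ex:cp2} is not itself a spin manifold. This leaves open the following question.

\begin{qu}\label{question}
Let $X$ be any real smooth projective uniruled variety, and suppose that $X(\R)$ is a connected spin manifold. Is $\Ah(X(\R))=0$?
\end{qu}

A positive answer would make the K3 surface a simply connected counterexample to Nash's conjecture. Theorem \ref{teo:main} gives this answer when $X$ is spin, and Corollary \ref{cor:maximal} gives it when $X$ is maximal. The real loci constructed in Section \ref{sec:rational} are spin manifolds, so no other Pontryagin number could take the place of $\Ah$.

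\begin{thebibliography}{BCHM}

\bibitem[AH]{AH} M.~F.~Atiyah, F.~Hirzebruch, \emph{Spin-manifolds and group actions}, in: Essays on Topology and Related Topics, Springer, 1970, 18--28.

\bibitem[AS]{AS} M.~F.~Atiyah, I.~M.~Singer, \emph{The index of elliptic operators III}, Ann. of Math. 87 (1968), 546--604.

\bibitem[Ba]{Ba} J.~Banecki, \emph{Optimal embedding dimension in the Nash--Tognoli theorem}, arXiv:2605.22928.

\bibitem[BGV]{BGV} N.~Berline, E.~Getzler, M.~Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem[Br]{Br} G.~Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[CM]{CM} F.~Catanese, F.~Mangolte, \emph{Real singular Del Pezzo surfaces and 3-folds fibred by rational curves, II}, arXiv:0803.2074.

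\bibitem[Co]{Co14} A.~Comessatti, \emph{Sulla connessione delle superficie razionali reali}, Ann. Mat. Pura Appl. 23 (1914), 215--283.

\bibitem[DK]{DK} A.~Degtyarev, V.~Kharlamov, \emph{Topological properties of real algebraic varieties: du c\^ot\'e de chez Rokhlin}, arXiv:math/0004134.

\bibitem[Ed]{Ed} A.~Edmonds, \emph{Orientability of fixed point sets}, Proc. Amer. Math. Soc. 82 (1981), 120--124.

\bibitem[Fr]{Fr} M.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982), 357--453.

\bibitem[GL]{GL} M.~Gromov, H.~B.~Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980), 423--434.

\bibitem[HBJ]{HBJ} F.~Hirzebruch, T.~Berger, R.~Jung, \emph{Manifolds and modular forms}, Vieweg, 1992.

\bibitem[Hi]{Hi} N.~Hitchin, \emph{Harmonic spinors}, Adv. Math. 14 (1974), 1--55.

\bibitem[KMM]{KMM} Y.~Kawamata, K.~Matsuda, K.~Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. 10 (1987), 283--360.

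\bibitem[Kh]{Kh} V.~Kharlamov, \emph{Vari\'et\'es de Fano r\'eelles (d'apr\`es C.~Viterbo)}, S\'eminaire Bourbaki, Ast\'erisque 276 (2002), 189--206.

\bibitem[Ki]{Ki} G.~Kineider, \emph{Topology of some smooth real Fano threefolds arising from blow-ups along rational curves}, arXiv:2611.21866.

\bibitem[Ko]{Ko98} J.~Koll\'ar, \emph{The Nash conjecture for threefolds}, Electron. Res. Announc. Amer. Math. Soc. 4 (1998), 63--73.

\bibitem[MW]{MW} F.~Mangolte, J.-Y.~Welschinger, \emph{Do uniruled six-manifolds contain Sol Lagrangian submanifolds?}, Int. Math. Res. Not. (2012), 1569--1602.

\bibitem[Na]{nash} J.~Nash, \emph{Real algebraic manifolds}, Ann. of Math. 56 (1952), 405--421.

\bibitem[Oc]{Oc} S.~Ochanine, \emph{Sur les genres multiplicatifs d\'efinis par des int\'egrales elliptiques}, Topology 26 (1987), 143--151.

\bibitem[SW]{SW} Z.~Sha, J.~Wang, \emph{Uniruledness and the sign of total scalar curvature}, arXiv:2609.26640.

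\bibitem[St]{St} S.~Stolz, \emph{Simply connected manifolds of positive scalar curvature}, Ann. of Math. 136 (1992), 511--540.

\end{thebibliography}

\end{document}
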